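\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\title{Effectivity in the question of Demailly-Peternell-Schneider}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand\rw{\rightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
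\begin{abstract}
Suppose that $(X,\Delta)$ is a projective log canonical pair with $-(K_X+\Delta)$ nef. We prove that every normal projective image $Y$ of $X$ has a non-zero pluri-anticanonical section. This replaces ``pseudo-effective'' by ``effective'' in the theorem of Chen and Zhang. For klt pairs we also prove an Iitaka-type lower bound for $\kappa(Y,-K_Y)$.
\end{abstract}
\maketitle

\section{\bf Introduction}

Nefness of the anticanonical divisor does not pass to the image of a morphism, and one would like to know how much positivity does. Answering a question of Demailly-Peternell-Schneider \cite{DPS}, Chen and Zhang \cite{CZ} proved that $-K_Y$ is pseudo-effective whenever $Y$ is a normal $\bQ$-Gorenstein image of a log canonical pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef. Their theorem has been refined by Ejiri-Gongyo \cite{EG} and Ejiri-Iwai-Matsumura \cite{EIM}, extended to generalized pairs by Han-Liu \cite{HLiu}, and extended to K\"ahler varieties by Fu-Wang \cite{FW}. When only nefness is assumed, none of these results produces a section.
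\medskip

\noindent{\bf Question A}. {\em In the theorem of Chen and Zhang, does some positive multiple of $-K_Y$ have a non-zero section?}
\medskip

The ground field is $\bC$. We show that the answer is yes, even if $K_Y$ is not $\bQ$-Cartier.
\medskip

\noindent{\bf Main Theorem}. {\em Let $(X,\Delta)$ be a projective log canonical pair, with $\Delta$ an effective $\bQ$-divisor, such that $L=-(K_X+\Delta)$ is nef. Let $f:X\rw Y$ be a surjective morphism onto a normal projective variety.
\begin{itemize}
\item[(1)] There is an integer $m>0$ such that $H^0(Y,\cO_Y(-mK_Y))\neq 0$.
\item[(2)] If $(X,\Delta)$ is klt and $f$ has connected fibers, with general fiber $F$, then
$$\kappa(Y,-K_Y)\ \geq\ \kappa(X,L)-\kappa(F,L|_F).$$
\end{itemize}}
\medskip

The closest earlier results are of two kinds. Chang \cite{Ch} and Benozzo-Brivio-Chang \cite{BBC} proved inequalities as in (2) when $L$ is already known to have enough sections, for instance when its stable base locus does not dominate $Y$. For $f=\mathrm{id}$, Question A contains the non-vanishing problem for nef anticanonical divisors. Lazi\'c-Matsumura-Peternell-Tsakanikas-Xie \cite{LMPTX} solved that problem up to numerical equivalence for threefolds with mild singularities, M\"uller \cite{Mu} solved it for klt threefolds, and \cite{O4} solves it for manifolds whose anticanonical bundle has a smooth semipositive metric. Theorem \ref{N} below settles it for all log canonical pairs, up to $\bQ$-linear equivalence.

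\begin{rem}
Besides published results, the proof uses two theorems from 2026 preprints of OpenAI: the existence of minimal models of generalized pairs \cite{O1}, and a special case of generalized abundance \cite{O2}. They are stated in Theorems \ref{mmp}(1) and \ref{ga} and are not reproved here.
\end{rem}

\begin{rem}
The examples in \cite{CZ} show that $-K_Y$ need not be nef, and that neither hypothesis on $(X,\Delta)$ can be dropped. Products give equality in (2). The next two examples show that the divisor in (1) need not be a log canonical boundary, and that (2) fails for log canonical pairs.
\end{rem}

\begin{exmp}
Let $V$ be the non-split extension of $\cO$ by $\cO$ on an elliptic curve, and let $X=Y=\bP(V)$. Then $-K_Y\sim 2C$ is nef, where $C$ is a section, and $2C$ is the only effective $\bQ$-divisor in its numerical class \cite[Example 1.7]{DPS94}.
\end{exmp}

\begin{exmp}
Let $H$ be ample on an elliptic curve $Y$, let $X=\bP(\cO\oplus H)$ and let $\Delta$ be the negative section. Then $L$ is nef and big, so the two sides of (2) are $0$ and $1$.
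\end{exmp}

We first find an effective divisor numerically equivalent to $L$. It differs from $L$ by an element of $\Pic^0(X)_\bQ$, which has to be removed. The Albanese map of a log canonical pair need not be isotrivial \cite{BFPT}, so the structure theory of the klt case does not apply. Instead we divide the Albanese variety into the directions in which $L$ is positive, where the twist can be absorbed, and the remaining ones. Along the latter, the Fourier-Mukai transform shows that either the twist is torsion, or $\Gm$ acts on a birational model and we can lower the dimension.

\section{\bf Proof of the Main Theorem}

We begin with the definitions and the known results that are used repeatedly. Unless otherwise stated, varieties are normal and projective and divisors have rational coefficients. We write $D\preceq D'$ if $D'-D$ is pseudo-effective. A {\it movable} class is a limit of classes of divisors without fixed part, and $D=P_\sigma(D)+N_\sigma(D)$ is Nakayama's decomposition \cite{Na}. By a {\it valuation} we mean the order of vanishing along a prime divisor over the variety. When no confusion can arise, pull-backs and birational transforms of a divisor are denoted by the same letter.

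\begin{defn} (Birkar-Zhang \cite{BZ})
A {\it nef b-divisor} $M$ on $X$ is a nef $\bQ$-Cartier divisor on a higher birational model, identified with its pull-backs. Its push-forward to $X$ is $M_X$. A {\it g-pair} $(X,B+M)$ consists of a divisor $B\geq0$ and a nef b-divisor $M$ such that the {\it adjoint divisor} $K_X+B+M_X$ is $\bQ$-Cartier. Log discrepancies are denoted by $a(v;X,B+M)$. A {\it CY structure} on $X$ is an lc g-pair with $K_X+B+M_X\sim_\bQ0$.
\end{defn}

The following facts are checked on a log resolution, using the inequality $v(\Gamma)\leq(\max_x\operatorname{mult}_x\Gamma)\,a(v;X')$ for $\Gamma\geq0$ on a smooth variety $X'$. The log discrepancies of two birational klt g-pairs are bounded by constant multiples of each other. If $X$ is klt and $\Gamma$ runs through effective $\bQ$-Cartier divisors with bounded classes on a fixed model, then there is a constant $c$ with
\begin{equation}\label{alpha}
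v(\Gamma)\leq c\cdot a(v;X)\quad\text{for all $v$ and $\Gamma$.}
\end{equation}

\begin{thm}\label{mmp}
Let $(X,B+M)$ be an lc g-pair with adjoint divisor $D$, where $X$ is $\bQ$-factorial and klt of dimension $n$.
\begin{itemize}
\item[(1)] Some $D$-MMP terminates. It ends with a Mori fiber space if $D$ is not pseudo-effective \cite[Lemma 4.4]{BZ}, and with a minimal model otherwise \rm(\cite[Theorem 1.1]{O1}, combined with \cite[Theorem 4.1]{HLi} or \cite{TX}).
\end{itemize}
Assume moreover that the g-pair is klt. Then the following hold \cite{BCHM}, \cite[\S4]{BZ}.
\begin{itemize}
\item[(2)] Every $D$-negative extremal ray contains a rational curve. If $D$ is big over a variety $A$, then some $D$-MMP over $A$ ends with a minimal model over $A$.
\item[(3)] If $L$ is nef, $rL$ is Cartier and $k>2nr$, then every contraction in a $(D+kL)$-MMP is $L$-trivial, and $L$ descends along it.
\item[(4)] Any finite set of exceptional valuations of log discrepancy at most $1$ is the set of exceptional divisors of a birational morphism $X_1\rw X$ with $X_1$ $\bQ$-factorial.
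\end{itemize}
\end{thm}

\begin{thm}[\cite{O2}]\label{ga}
On a klt variety with $K_X\equiv0$, every nef $\bQ$-Cartier divisor is numerically equivalent to a semiample one.
\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Fi}, \cite[Theorem 1.2]{HLiu}}]\label{cbf}
Let $f:X\rw Z$ be surjective and let $(X,B+M)$ be a g-pair which is lc over the generic point of $Z$, with adjoint divisor $\sim_\bQ f^*D_Z$. Then there is a g-pair $(Z,B^Z+M^Z)$ with adjoint divisor $\sim_\bQ D_Z$, which is lc (resp.\ klt) if $(X,B+M)$ is. If $f$ has connected fibers, then $1-\operatorname{coeff}_w$ of its crepant boundary is the lc threshold of the fiber over $w$. In the lc case this reads
\begin{equation}\label{disc}
a(w;Z,B^Z+M^Z)=\min\{a(v;X,B+M)/m\ :\ v|_{\bC(Z)}=mw,\ m>0\}.
\end{equation}
\end{thm}

\begin{thm}[{Birkar \cite[Theorems 1.1 and 1.8]{BAB}}]\label{bab}
Fix $\varepsilon>0$. The $\varepsilon$-lc Fano varieties of a given dimension are bounded. Given $X$ and a bounded subset of $N^1(X)$, there is $\delta>0$ such that $(X,B+\delta\Gamma)$ is lc whenever $(X,B)$ is $\varepsilon$-lc and $B,\Gamma\geq0$ have classes in this subset.
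\end{thm}

\begin{defn}
Let $X$ be $\bQ$-factorial and klt. For $\varepsilon>0$, let $\cK_\varepsilon(X)\subset N^1(X)_{\mathbb R}$ be the closure of the set of adjoint classes of g-pairs satisfying $a(v;X,B+M)\geq\varepsilon\,a(v;X)$ for all $v$. Put $\cK(X)=\bigcup_{\varepsilon>0}\cK_\varepsilon(X)$.
\end{defn}

These sets are convex, and $K_X\in\cK(X)$. Let $\theta\in\cK_\varepsilon(X)$. Then $K_X\preceq\theta$. If $R$ is pseudo-effective, then (\ref{alpha}) gives $\theta+\delta R\in\cK_{\varepsilon/2}(X)$ for $0\leq\delta\leq\delta_0(\varepsilon,R)$. If $\theta$ is rational and $H$ is ample, then $\theta+H$ is itself the adjoint class of a g-pair as in the definition, since ample divisors can be added to the nef part.

\subsection*{Decomposing pseudo-effective divisors}
The use of Mori fiber spaces at a pseudo-effective threshold goes back to \cite{DHP,Go}.

\begin{lem}\label{thr}
Let $D$ and $N\not\equiv0$ be pseudo-effective divisors on a $\bQ$-factorial klt variety $X$, and put $\tau=\max\{t:tN\preceq D\}$. Assume that $D$ and $D-\tau'N$ lie in $\cK(X)$ for some $\tau'>\tau$. Then $\tau$ is rational. Moreover there are a birational contraction $X\dashrightarrow X_2$ and a $\bQ$-factorial klt Mori fiber space $f:X_2\rw Z$ on which $N$ is $f$-ample and $D-\tau N$ is $f$-trivial.
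\end{lem}

\begin{proof}
The segment from $D$ to $D-\tau'N$ lies in one $\cK_\varepsilon(X)$. Take a rational $s\in(\tau,\frac{\tau+\tau'}2)$ and an ample $H$ such that $D-sN+H$ is not pseudo-effective. The MMP for this class ends with a Mori fiber space $X_2\rw Z$, where $X_2$ is $\varepsilon'$-lc with $\varepsilon'>0$ independent of $s$. By Theorem \ref{bab}, a general fiber contains a general complete intersection curve $C$ with $-K_{X_2}\cdot C\leq c$, where $c$ is independent of $s$. This curve lies in the smooth locus of $X_2$, and pseudo-effective classes are non-negative on it. Hence
$$(D-sN)\cdot C<0\leq(D-\tau N)\cdot C,$$
and $K_X\preceq D-\tau'N$ gives $0<(\tau'-s)N\cdot C\leq c$. So $(D\cdot C)/(N\cdot C)$ lies in $[\tau,s)$ and has bounded denominator. It equals $\tau$ when $s$ is close to $\tau$.
\end{proof}

\begin{lem}\label{curve}
Let $f:X\rw Z$ have connected fibers, and let $(X,B+(M+N))$ be a klt g-pair as in Theorem \ref{cbf}, where $M$ and $N$ are nef b-divisors. Let $f':X'\rw Z'$ be a sufficiently high smooth model and $B'$ the crepant boundary on $X'$. Let $C\subset Z'$ be a general complete intersection curve and $F$ a general fiber of $X_C=f'^{-1}(C)\rw C$. Suppose that $0\leq\Gamma\sim_\bQ N|_{X_C}-\lambda F$, and that $(F,(B'+\delta\Gamma)|_F)$ is sub-lc for a rational $\delta\in(0,1]$. Then $M^Z\cdot C\geq\delta\lambda$.
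\end{lem}

\begin{proof}
By Bertini's theorem the discriminant commutes with restriction to $C$. So the moduli part of $(X_C,B'+(M+N))\rw C$ has degree $M^Z\cdot C$. Replace $B'$ by $B'+\delta\Gamma$ and $N$ by $(1-\delta)N$. The adjoint divisor drops by $\delta\lambda F$ and the discriminant does not drop. Thus the new moduli part has degree at most $M^Z\cdot C-\delta\lambda$. On the normalized main component of $X\times_ZC$ the new boundary becomes effective after adding fibers, which does not change the moduli part. Hence this degree is non-negative by Theorem \ref{cbf}.
\end{proof}

Let $D$ be a divisor on a $\bQ$-factorial variety $X$. We say that a nef b-divisor $N$ {\it dominates} $D$ if, on every sufficiently high smooth model $p:X'\rw X$, every movable class $R$ with $p_*R\preceq D$ satisfies $R\preceq N$. Movable classes satisfy $R\preceq p^*p_*R$. So a nef divisor $N$ on $X$ itself dominates every $D\preceq N$.

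\begin{prop}\label{W}
Let $X$ be $\bQ$-factorial and klt with $0\in\cK(X)$. Let $N$ be a nef b-divisor with $\eta N_X\preceq-K_X$ for some $\eta>0$. If $D$ is pseudo-effective and dominated by $N$, then $D\equiv E+M_X$ for a divisor $E\geq0$ and a nef b-divisor $M$.
\end{prop}

\begin{proof}
We use induction on $\dim X$. If $N_X\equiv0$, then $N\equiv0$ by the negativity lemma, so $P_\sigma(p^*D)\equiv0$. Then the rational class of $D$ contains an effective real divisor, and hence an effective rational one. Assume that $N_X\not\equiv0$.
\smallskip

{\it Step 1. A Mori fiber space.} For small $\delta>0$, both $K_X+\delta(-K_X-\eta N_X)$ and $-\delta K_X$ lie in $\cK(X)$. By convexity so does $-\delta^2\eta N_X$. Small positive multiples of $D$ also lie in $\cK(X)$. Hence Lemma \ref{thr} applies to small multiples of $D$ and $N_X$. Replacing $D$ by $D-\tau N_X$, we may assume that there is a Mori fiber space $X\dashrightarrow X_2\overset{f}{\rw}Z$ on which $D$ is $f$-trivial and $N_{X_2}$ is $f$-ample. If $Z$ is a point, put $Z_1=Z$ and go to Step 4.

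Choose a flat birational model $f^\flat:X^\flat\rw Z^\flat$ of $f$. Here $Z^\flat$ is smooth, and $X^\flat$ is a possibly non-normal variety dominating $X$, $X_2$ and a model carrying $N$. Fix an ample divisor $H$ on $X^\flat$ and put $N_j=N+H/j$.
\smallskip

{\it Step 2. The base.} We claim that for $j\gg0$ there are g-pairs $(X_2,B_j+(M_j+\eta_jN_j))$, with $\eta_j$ tending to a positive limit and with log discrepancies $a_j$, such that:
\begin{itemize}
\item[(i)] $a_j(v)\geq\varepsilon\,a(v;X_2)$ for a fixed $\varepsilon>0$;
\item[(ii)] the adjoint divisor is $\sim_\bQ f^*\theta_j$, and $\theta_j\rw0$ in $N^1(Z)$;
\item[(iii)] $a_j(P)\leq1$ for every prime divisor $P\subset X$ which is vertical over $Z$.
\end{itemize}
Indeed, for all small rational $\eta>0$ the class $-\eta N_X$ lies in one $\cK_{\varepsilon_0}(X)$. Take g-pairs on $X$ approximating it, and add $\eta N_j$ to their nef parts. If $\eta$ is small, the log discrepancies stay above $\frac{\varepsilon_0}2a(v;X)$ by (\ref{alpha}), and the adjoint classes now tend to $0$. Pushing forward to $X_2$ changes the log discrepancies by a quantity which is linear in the adjoint class, hence by $o(1)\,a(v;X)$. Since $N_{X_2}$ is $f$-ample and $\rho(X_2/Z)=1$, we obtain (ii) after changing $\eta$ by $o(1)$. Now (iii) holds up to $o(1)$, and it can fail only for the finitely many $P$ contracted on $X_2$. We correct this by adding $o(1)f^*J$ to $B_j$, where $J\geq0$ contains their images. These changes preserve (i), with a smaller $\varepsilon$.

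Theorem \ref{cbf} gives klt g-pairs $(Z,B_j^Z+M_j^Z)$. By (iii) and (\ref{disc}), the valuations of $Z$ induced by vertical prime divisors of $X$ have log discrepancy at most $1$ for all of them. Let $Z_1\rw Z$ extract exactly the exceptional ones. Then every vertical prime divisor of $X$ dominates a prime divisor of $Z_1$, and every prime divisor of $Z_1$ arises in this way. The g-pairs pull back crepantly to g-pairs on $Z_1$. For a fixed $j_0$, (i) gives $a_j\geq\varepsilon a_{j_0}$, and by (\ref{disc}) the same inequality holds on the base. Therefore $0\in\cK(Z_1)$.
\smallskip

{\it Step 3. A nef b-divisor on the base.} Let $e=\dim X-\dim Z$, and let $d$ be the numerical dimension of $N$ on a general fiber $F$ of $f^\flat$. Put
$$u=N^dH^{e-d}\cdot F>0,\qquad G=f^\flat_*(N^{d+1}H^{e-d}).$$
Since $f^\flat$ is flat, the divisor class $G$ (a Deligne pairing) commutes with base change. In particular it is nef, and the same formula computes its pull-back on higher models. We claim that $cG_{Z_1}\preceq-K_{Z_1}$ for some $c>0$.

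Let $C$ be a curve as in Lemma \ref{curve}, with $G\cdot C>0$. We have $N_j^{e+1}\cdot X_C\geq j^{d-e}G\cdot C$ and $N_j^e\cdot F\leq c_1j^{d-e}$ for a fixed integer $c_1$. Put $\lambda=G\cdot C/(2(e+1)c_1)$. By Siu's criterion \cite[Theorem 2.2.15]{La}, $N_j-\lambda F$ is big on $X_C$, so it is $\bQ$-linearly equivalent to some $\Gamma\geq0$. On a general fiber, $\Gamma$ is pulled back from a divisor of bounded degree on a fiber of a fixed resolution of $X^\flat$. Condition (i) says that a certain sub-pair is sub-lc, so it restricts to general fibers. As in (\ref{alpha}), Lemma \ref{curve} therefore applies to $\eta_jN_j$ and $\eta_j\Gamma$, with $\delta$ independent of $j$, of $C$ and of the model. We get $M_j^Z\cdot C\geq c\,G\cdot C$ for a fixed $c>0$. By the duality theorem of \cite{BDPP}, $cG\preceq M_j^Z$ on a high model. Thus $cG_{Z_1}\preceq\theta_j-K_{Z_1}$, and the claim follows as $j\rw\infty$.
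\smallskip

{\it Step 4. Descending $D$.} Up to $\bQ$-linear equivalence, the transform of $D$ on $X_2$ is the pull-back of a divisor on $Z$. Take a smooth model with morphisms $p:X'\rw X$, $X'\rw X_2$ and $g:X'\rw Z_1$. On a very general fiber of $g$, the divisor $p^*D$ is pseudo-effective and exceptional over the fiber of $f$. Such a divisor is effective and equal to its own negative part $N_\sigma$ (see \cite[III.5.14]{Na}). So the horizontal part of $p^*D$ is effective.

Let $\Xi$ be the largest divisor on $Z_1$ with $p_*g^*\Xi\leq D$. It exists by the choice of $Z_1$. For a suitable $p$-exceptional $E_0\geq0$ we have
$$p^*D+E_0=g^*\Xi+E_h+E_v,$$
where $E_h\geq0$ is horizontal and exceptional over $X_2$, and $E_v\geq0$ is vertical. By maximality, over each prime divisor of $Z_1$ some dominating prime divisor is missing from $E_v$. In other words, $E_v$ is very exceptional over $Z_1$. Restriction to a very general fiber shows that $E_h\leq N_\sigma(p^*D+E_0)$, so $g^*\Xi+E_v$ is pseudo-effective. Now $E_v-N_\sigma(g^*\Xi+E_v)$ is numerically equivalent over $Z_1$ to a movable class. By \cite[Lemma 3.3]{Bi} it is $\leq0$. Hence $\Xi$ is pseudo-effective.

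Next, $G/u$ dominates $\Xi$. Let $r:Z'\rw Z_1$ be a high smooth model and $R$ a movable class with $r_*R\preceq\Xi$. Take $X'$ sufficiently high, with a morphism $f':X'\rw Z'$. Then $p_*P_\sigma(f'^*R)\preceq p_*g^*\Xi\preceq D$, so $P_\sigma(f'^*R)\preceq N$. As $R$ is movable, the image of $N_\sigma(f'^*R)$ in $Z'$ has codimension at least $2$. Intersecting with $N^dH^{e-d}$ and pushing forward gives $uR\preceq G$.

By induction, $\Xi$ has the required decomposition (trivially so if $Z$ is a point). By the negativity lemma so does $g^*\Xi$, and hence so does $D\geq p_*g^*\Xi$.
\end{proof}

\subsection*{Producing a boundary}
The next lemma adapts to $-K_X$ the theorem of \cite{O3} on minimal metrics of nef klt adjoint divisors. Extremal sections are used for this purpose there and in \cite[\S3]{CP}. Weights are normalized so that a section $s$ gives the weight $\log|s|^2$. A weight $\varphi$ on $-K_X$ defines a measure $e^{-\varphi}$.

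\begin{lem}\label{lelong}
Let $X$ be canonical with $L=-K_X$ nef, and let $\pi:X'\rw X$ be a resolution. Let $\varphi_0$ be a smooth weight and $\varphi$ a psh weight on $\pi^*L$. Assume that $\mu_0=e^{\delta\varphi_0-(1+\delta)\varphi}$ has finite mass for some $\delta>0$. Then a psh weight on $\pi^*L$ with minimal singularities has zero Lelong numbers.
\end{lem}

\begin{proof}
Fix $x\in X'$. It suffices to find a psh weight with zero Lelong number at $x$. Choose a very ample $H$ on $X$, with a smooth psh weight $\varphi_H$, such that $mL+H$ is free whenever $m>0$ and $mL$ is Cartier. For $s\in H^0(X,mL+H)$ put
$$I(s)=\int|s|^{2\beta}e^{-\beta\varphi_H-(1+\delta)\varphi},\qquad\beta=\delta/m.$$
Let $s_m$ minimize $I$ among the sections with a given non-zero value at $x$, and rescale so that $I(s_m)=1$. Put $\psi_m=\frac1m(\log|s_m|^2-\varphi_H)$. Then $\mu_m=e^{\delta(\psi_m-\varphi_0)}\mu_0$ is a probability measure. By compactness of quasi-psh functions, $\sup(\psi_m-\varphi_0)$ is bounded, and a subsequence of $\psi_m$ converges almost everywhere to a psh weight $\psi$ on $\pi^*L$. Put $w=\psi-\psi_m$. By dominated convergence,
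$$\epsilon_m:=\mu_m\{w\leq-1\}\rw0.$$

Suppose that $\psi$ has a positive Lelong number at $x$. Fix $k$ such that $e^{-k(\psi-\varphi_0)}e^{-\varphi_0}$ has infinite mass near $x$. Fix a smooth function $g$ on $\mathbb R$ with $g(0)=0$, $k\leq g'\leq k+1$ and $g''>0$. Fix a smooth $\chi:\mathbb R\rw[0,1]$ equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Let $U\subset X\setminus\{s_m=0\}$ be an affine open set over which $\pi$ is an isomorphism. On $U$ the function $w$ is psh, and $\mu_m$ is given by a psh weight on $-K_U$. H\"ormander's estimate yields a holomorphic function $h$ on $U$ with
\begin{equation}\label{hor}
\int|h-\chi(w)|^2e^{-g(w)}d\mu_m\leq\sup\big(\chi'^2e^{-g}/g''\big)\,\epsilon_m.
\end{equation}
(Exhaust $U$ by Stein domains and take smooth psh $w_i\searrow w$ on them. Solve $\bar\partial u_i=\bar\partial\chi(w_i)$ using $i\partial\bar\partial g(w_i)\geq g''(w_i)\,i\partial w_i\wedge\bar\partial w_i$, and let $h$ be a limit of $\chi(w_i)-u_i$.)

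Put $k'=k+1$ and $w_+=\max(w,0)$. Since $g(w)\leq k'w_+$, we get $\int|h|^2e^{-k'w_+}d\mu_m=O(\epsilon_m)$. For $m\geq\delta+k'$ this shows that $s=hs_m$ is locally $L^2$ on $X_{\rm reg}$, so $s\in H^0(X,mL+H)$. Near $x$ we have $\chi(w)=1$ and $g(w)\leq kw$. Hence (\ref{hor}) and the choice of $k$ force $s(x)=s_m(x)$. For $m\gg0$, the inequalities of H\"older and Jensen give
$$I(s)^{1/\beta}=\Big(\int|h|^{2\beta}d\mu_m\Big)^{1/\beta}\leq\Big(\int|h|^2e^{-k'w_+}d\mu_m\Big)\Big(\int e^{\delta w_+}d\mu_m\Big)^{k'/\delta}.$$
The last integral is at most $1+\int e^{\delta(\psi-\varphi_0)}d\mu_0<\infty$. So $I(s)<1$ for large $m$, contradicting the choice of $s_m$.
\end{proof}

We shall prove the following statement by induction on $n$. It is trivial for $n=0$.
\smallskip

\noindent$(N_n)$ \ {\em If $(X,B)$ is an lc pair of dimension at most $n$ and $-(K_X+B)$ is nef, then $\kappa(X,-(K_X+B))\geq0$.}

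\begin{prop}\label{key}
Assume $(N_{n-1})$. Let $X$ be a $\bQ$-factorial variety of dimension at most $n$ having a CY structure. If every CY structure on $X$ has all log discrepancies at least $1$, then $X$ is canonical and $K_X\equiv0$.
\end{prop}

\begin{proof}
Clearly $X$ is canonical, and a CY structure has the form $(X,0+M)$. For small $\varepsilon>0$ the g-pair $(X,(1+\varepsilon)M)$ is klt. Its adjoint class $\varepsilon M_X$ is movable, so its MMP contracts no divisor. Small modifications preserve CY structures and their log discrepancies. We may therefore assume that $L=-K_X$ is nef. Suppose that $L\not\equiv0$.
\smallskip

{\it Step 1.} Let $X_1\rw X$ be a $\bQ$-factorial klt model with $0\in\cK(X_1)$ and $\eta L\preceq-K_{X_1}$ for some $\eta>0$. We claim that for every prime divisor $S\subset X_1$,
\begin{equation}\label{nodiv}
tS\preceq L\quad\Longrightarrow\quad t\leq a(S;X)-1.
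\end{equation}
Otherwise take a rational $t>a(S;X)-1$ with $tS\preceq L$. Proposition \ref{W} gives $L\equiv tS+E+M'_{X_1}$. Adding a numerically trivial divisor to $M'$ turns this into a $\bQ$-linear equivalence. Pushing forward, we get a g-pair on $X$ with adjoint divisor $\sim_\bQ0$, for which $S$ has log discrepancy at most $a(S;X)-t<1$. By hypothesis it is not lc. But then a convex combination of it with the g-pair $(X,0+L)$ is a CY structure with an lc place, a contradiction.

Taking $X_1=X$, we see that no non-zero effective divisor $E$ on $X$ satisfies $E\preceq L$.
\smallskip

{\it Step 2. $X$ is rationally connected.} By \cite[Theorem 1.1]{MW}, a finite quasi-\'etale cover $\tilde X$ of $X$ is a locally constant fibration over a klt variety $T$ with $K_T\equiv0$, with rationally connected fiber $F$. Suppose that $\dim T>0$. By $(N_{n-1})$, $H^0(F,-mK_F)\neq0$ for some $m>0$. A resolution of the index one cover of $T$ has Kodaira dimension $0$. So linear representations of $\pi_1(T)$ have virtually abelian image \cite[Theorems 5.1 and 7.8]{Ca}. After a finite \'etale base change, the monodromy on $H^0(F,-mK_F)$ thus has a common eigenvector. It defines an effective divisor numerically equivalent to $-mK_{\tilde X}$. Its image in $X$ contradicts Step 1.
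\smallskip

{\it Step 3. Lelong numbers.} Let $\pi:X'\rw X$ be a resolution and $\varphi$ a psh weight on $\pi^*L$ with minimal singularities. Let $\nu(v)$ be its generic Lelong number along $v$, and let $\fa_m$ be the multiplier ideal of $m\varphi$. Demailly's approximation gives $v(\fa_m)\leq m\nu(v)\leq v(\fa_m)+a(v;X')$, see \cite[\S5]{BFJ}. By Nadel vanishing there is a fixed $H'$ such that $\cO(m\pi^*L+H')\otimes\fa_m$ is globally generated whenever $mL$ is Cartier. Push a general member forward to $X$ and divide by $m$. We obtain divisors $\Gamma_m\geq0$ whose classes tend to $L$, with
$$|v(\Gamma_m)-\nu(v)|\leq O(1/m)\,a(v;X)\quad\text{uniformly in }v.$$
In particular $c_0=\inf_va(v;X)/\nu(v)$ is positive. We claim that $c_0>1$.

Suppose that $c_0\leq1$. Then $a(S;X)-c_0\nu(S)<1$ for some prime divisor $S$ over $X$. Indeed, otherwise $(X,c\Gamma_m)$ is $\frac12$-lc for every $c\in(c_0/2,c_0)$ and $m\gg0$. By Theorem \ref{bab}, $(X,(c+\delta)\Gamma_m)$ is then lc, with $\delta>0$ independent of $c$ and $m$. This gives $c+\delta\leq c_0$ for all such $c$, which is absurd.

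Choose a rational $c\in(0,c_0)$ with $a(S;X)-c\nu(S)<1$. For $m\gg0$ consider the g-pairs $(X,c\Gamma_m+(1-c)L)$. Their log discrepancies are at least $\frac12(1-c/c_0)a(v;X)$, that of $S$ is less than $1$, and their adjoint classes tend to $0$. Let $X_1\rw X$ extract only $S$, with $X_1=X$ if $S\subset X$. The crepant pull-backs show that $0\in\cK(X_1)$ and $(1-c)L\preceq-K_{X_1}$. The divisors $\Gamma_m$ show that $\nu(S)S\preceq L$. This contradicts (\ref{nodiv}), so $c_0>1$.

Now fix $c\in(1,c_0)$. Locally put $\varphi_m=\frac1m\log\sum|g_i|^2$, where the $g_i$ generate $\fa_m$. Then $e^{m(\varphi_m-\varphi)}$ is integrable. For $m\gg0$ we have $\frac c{m-c}v(\fa_m)<a(v;X)$ for all $v$. So $e^{-cm\varphi_m/(m-c)}$ is integrable against the measure of a smooth weight on $L$. By H\"older's inequality so is $e^{-c\varphi}$. Lemma \ref{lelong} now shows that $\varphi$ has zero Lelong numbers. Thus all $\fa_m$ are trivial.
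\smallskip

{\it Step 4.} We finish by the method of \cite{DPS,LP,LMPTX}. By the hard Lefschetz theorem \cite[Theorem 0.1]{DPS}, $H^0(X',\Omega^{\dim X-i}\otimes\cO(m\pi^*L))$ surjects onto $H^i(X',K_{X'}+m\pi^*L)$. The polynomial $\chi(K_{X'}+m\pi^*L)$ takes the value $\pm1$ at $m=0$. So for some $p$ there are non-zero maps $\cO_X(-mL)\rw\Omega_X^{[p]}$ for infinitely many $m>0$. Let $\mathcal F$ be the sum of their images. Completing any one of these maps to a generic basis of $\mathcal F$ and taking the determinant, we find effective divisors $E_m\sim c_1(\mathcal F)+mL$ for arbitrarily large $m$. At most one of them is zero.

By \cite[Theorem 1.4]{Ou}, subsheaves of $\Omega_X^{[1]}$ have non-positive degree on every movable curve class. By \cite[Theorem 4.2]{GKP} the same holds for $\Omega_X^{[p]}$. Hence $c_1(\mathcal F)\preceq0$ and $E_m\preceq L$, contradicting Step 1.
\end{proof}

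\subsection*{Positivity along the Albanese variety}
Let $X$ be $\bQ$-factorial and klt, with Albanese morphism $\alpha:X\rw A$. Since $A$ contains no rational curves, every MMP below is an MMP over $A$. For a pseudo-effective divisor $D$ put
$$\fF(D)=\{P\text{ a nef divisor on }A\ :\ \varepsilon\alpha^*P\preceq D\text{ for some }\varepsilon>0\}.$$
This set is closed under sums and is unchanged by a $D$-MMP. It can only grow when $D$ is pushed forward by a birational contraction.

\begin{lem}\label{face}
Let $(X,B+M)$ be a $\bQ$-factorial klt g-pair whose adjoint divisor $D$ is pseudo-effective.
\begin{itemize}
\item[(1)] For every $G\geq0$ we have $\fF(D+B+G)=\fF(D+G)$.
\item[(2)] If $D$ is nef and $P\in\fF(D)$, then $D-\varepsilon\alpha^*P$ is nef for small $\varepsilon>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\theta\in\cK(X)$ be rational, and apply Theorem \ref{mmp}(2) to $\theta+H$ for small ample $H$. If $\theta$ is $\alpha$-nef, we see that it is nef. If $\theta+\alpha^*P$ is pseudo-effective for some $P$, then $\theta+H$ has a minimal model over $A$, on which it is nef. So $\theta$ is pseudo-effective.

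For (1), replacing $B$ by $B+\delta G$ reduces us to $G=0$. Suppose that $R=D+B-\alpha^*P$ is pseudo-effective. The classes $D-\delta B$ with $0\leq\delta\leq1$ lie in one $\cK_\varepsilon(X)$. So for small $\delta>0$,
$$(1+\delta)D-\delta\alpha^*P=D-\delta B+\delta R\in\cK(X).$$
This class is therefore pseudo-effective. For (2), we may assume that $\alpha^*P\preceq D$. Then $D+\delta(D-\alpha^*P)$ lies in $\cK(X)$ and is $\alpha$-nef, hence nef.
\end{proof}

\begin{prop}\label{num}
Assume $(N_{n-1})$. Let $X$ be a $\bQ$-factorial variety of dimension at most $n$ having a CY structure. Let $(X,B+M)$ be a klt g-pair whose adjoint divisor $D$ is pseudo-effective. Then $D$ is numerically equivalent to an effective divisor, and there is an $\alpha$-big divisor $G\geq0$ with $\fF(D+G)=\fF(D)$.
\end{prop}

\begin{proof}
We use induction on $\dim X$. By Proposition \ref{key} there are two cases.
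\smallskip

{\it Case 1. $X$ is canonical and $K_X\equiv0$.} Theorem \ref{ga}, applied on a minimal model of $D$, gives the first assertion. By \cite[Theorem 8.3]{Ka} and \cite{Xu}, $X=(\tilde A\times F)/\Sigma$. Here $F$ is the connected fiber of $\alpha$, and $\Sigma$ is the kernel of an isogeny $\tilde A\rw A$, acting diagonally. Since $h^1(\cO_X)=\dim A$, we have $H^1(F,\cO_F)^\Sigma=0$. So the summand $\operatorname{Hom}(\tilde A,\Pic^0F)_\bQ$ of $N^1(\tilde A\times F)_\bQ$ has no invariants. Hence $D\equiv\alpha^*P+\rho^*D_0$, where $\rho:X\rw F/\Sigma$ is the projection. Restriction to general fibers shows that $P$ and $D_0$ are pseudo-effective. Let $G$ be the pull-back of an effective ample divisor on $F/\Sigma$. If $\alpha^*P'\preceq D+G$, then restriction to a general fiber of $\rho$ gives $P'\preceq P$, so $\alpha^*P'\preceq D$.
\smallskip

{\it Case 2. Some prime divisor $S$ over $X$ has log discrepancy less than $1-b$ for some CY structure, where $b>0$ is rational.} Replace $(X,B+M)$ by its convex combination with this structure, giving it a small weight $\lambda>0$. It remains klt, and $D$ becomes $\lambda D$. We may thus assume that $a(S;X,B+M)\leq1-b$ and that $D-bS$ is not pseudo-effective on the models containing $S$. Let $\pi:X_1\rw X$ extract only $S$, with $X_1=X$ if $S\subset X$. By Lemma \ref{thr}, $\tau=\max\{t:tS\preceq\pi^*D\}<b$ is rational. So $D_1=\pi^*D-\tau S$ is the adjoint divisor of a klt g-pair with $S$ in its boundary.

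Pass to a minimal model of $D_1$. By maximality of $\tau$, the divisor $S$ is not contracted, and $D_1-\varepsilon S$ is still not pseudo-effective for any $\varepsilon>0$. Now run the MMP for $(D_1-\varepsilon S)+kD_1$ with $\varepsilon$ small and $k\gg0$. By Theorem \ref{mmp}(3) it is $D_1$-trivial. It ends with a Mori fiber space $f:X_2\rw Z$ on which $D_1\sim_\bQ f^*D_Z$ and $S$ is $f$-ample. The variety $Z$ is $\bQ$-factorial with Albanese variety $A$. By Theorem \ref{cbf} it has a CY structure, and $D_Z$ is the adjoint divisor of a klt g-pair. By induction $D_Z$ is numerically equivalent to an effective divisor. Hence so is $D$.

Let $G_Z$ be given by induction. Then $G_2=S+f^*G_Z$ is $\alpha$-big on $X_2$, and Lemma \ref{face}(1) gives
$$\fF(f^*D_Z+G_2)=\fF(D_Z+G_Z)=\fF(D_Z)\subset\fF(D).$$
Pull $G_2$ back to a common resolution and push it forward to $X$. The result $G$ is effective and $\alpha$-big. The transform of $\pi^*(D+G)$ on $X_2$ is at most $f^*D_Z+cG_2$ for some $c>0$, because $S\leq G_2$. So $\fF(D+G)\subset\fF(D)$.
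\end{proof}

\subsection*{From numerical to linear equivalence}
Invariant anticanonical sections under torus actions also appear in \cite{Mu,O5}.

\begin{lem}\label{git}
Assume $(N_{n-1})$. Let $(X,B)$ be an lc pair of dimension $n$ with $L=-(K_X+B)$ nef. If $\Gm$ acts non-trivially on $X$ preserving $B$, then $\kappa(L)\geq0$.
\end{lem}

\begin{proof}
We may assume that the action is faithful. Give $L$ its natural linearization. Write $w_-$ and $w_+$ for the weights of a linearized divisor at the two limits of a general orbit, with signs chosen so that $w_+-w_-$ is its degree on the orbit closure. The variety $X$ is equivariantly birational to some $Z_0\times\bP^1$. On a general $\bP^1$, the pull-back of $L$ is equivariantly $-(K_{\bP^1}+b_-[0]+b_+[\infty])$, and $b_\pm\leq1$ since $(X,B)$ is lc. So $z\partial_z$ is a regular invariant section, and $w_-(L)\leq0\leq w_+(L)$.

Choose an ample linearized $H$. After a twist by a rational character, $w_-(H)<0<w_+(H)$ and no fixed component has weight zero. For small $t>0$, the weights of $L+tH$ on the fixed components are non-zero with signs independent of $t$. By the Hilbert-Mumford criterion its semistable locus $U$ is non-empty, is independent of $t$, and consists of stable points. The quotient $Z=U/\Gm$ is normal and projective of dimension $n-1$. Both $L$ and $H$ descend to $\bQ$-Cartier divisors on $Z$. As $L_Z+tH_Z$ is ample, $L_Z$ is nef.

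Let $\mu_r\subset\Gm$ contain the stabilizers of all points of $U$. Then $U/\mu_r\rw Z$ is a $\Gm$-torsor. By the Hurwitz formula, $K_U+B$ is the pull-back of the log canonical divisor of an invariant lc pair on $U/\mu_r$. That pair is pulled back from an lc pair $(Z,B_Z)$, and $L_Z\sim_\bQ-(K_Z+B_Z)$. By $(N_{n-1})$, some multiple $mL$ has a non-zero invariant section $s$ on $U$.

Let $\sigma\neq0$ be an invariant section of a multiple of $L+tH$. For each $k>0$, $s^k\sigma$ is an invariant section on $U$ of an ample linearized divisor with semistable locus $U$. A power of it is therefore regular on $X$. So $k\operatorname{div}(s)+\operatorname{div}(\sigma)\geq0$ for all $k$, and $s$ is regular on $X$.
\end{proof}

\begin{thm}\label{N}
Let $(X,B)$ be a projective lc pair such that $L=-(K_X+B)$ is nef. Then $\kappa(X,L)\geq0$.
\end{thm}

\begin{proof}
Let $n=\dim X$ and assume $(N_{n-1})$. We may assume that $(X,B)$ is $\bQ$-factorial and dlt. Write $B=S+B_0$ with $S=\lfloor B\rfloor$. An $L$-trivial birational contraction is crepant for $(X,B)$, and it preserves $\kappa(L)$ and the nefness of $L$.
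\smallskip

{\it Step 1.} Fix $k\gg0$ and run the MMP for the klt g-pair $(X,B_0+kL)$, whose adjoint divisor is $(k-1)L-S$. It is $L$-trivial. Suppose that it ends with a Mori fiber space over $Z$. Then $L$ is pulled back from $Z$ and $S$ is relatively ample, so a component $T$ of $S$ dominates $Z$. By adjunction and $(N_{n-1})$, we have $\kappa(L|_{T^\nu})\geq0$ on the normalization of $T$. Hence $\kappa(L)\geq0$.

We may therefore assume that $(k-1)L-S$ is nef, where $X$ is $\bQ$-factorial, $(X,B)$ is lc and $(X,B_0)$ is klt. Put
$$N=K_X+B_0+(k+1)L=kL-S.$$
Then $N$ is nef, $L\preceq N$ and $S\preceq kN$. The Albanese morphism $\alpha:X\rw A$ is surjective with connected fibers \cite[Corollary 2]{Zh}. The g-pair $(X,B+L)$ is a CY structure, so Proposition \ref{num} is available.
\smallskip

{\it Step 2. The positive directions.} A nef divisor on $A$ is numerically the pull-back of an ample divisor from the quotient by an abelian subvariety, which we call its kernel. Since $\fF(N)$ is closed under sums, it has an element whose kernel $A_0$ lies in the kernels of all the others. Write this element as $q^*H$, where $q:A\rw A'=A/A_0$ and $H$ is ample. By Lemma \ref{face}(2), $N+(N-\varepsilon\alpha^*q^*H)$ is the nef adjoint divisor of a klt g-pair. By Proposition \ref{num} it is numerically equivalent to an effective divisor. Adding $2S$, we find $l>0$, an ample $H'$ on $A'$ and $P_0\in\Pic^0(A)$ such that $lL$ is Cartier and
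\begin{equation}\label{twist}
H^0\big(X,\,lL-\alpha^*q^*H'+\alpha^*P_0\big)\neq0.
\end{equation}
If $P_0|_{A_0}$ is torsion, then $q^*H'-P_0$ is $\bQ$-linearly equivalent to the pull-back of an ample divisor on $A'$, and $\kappa(L)\geq0$. We show that either this happens or Lemma \ref{git} applies.
\smallskip

{\it Step 3. A polarized model.} Proposition \ref{num} gives $0\leq E\equiv N$ and an $\alpha$-big $G\geq0$. By Lemma \ref{face}(1) and $S\preceq kN$, we have $\fF(N+G+B)=\fF(N)$. Choose $\delta>0$ such that $\Theta=B_0+\delta(G+B)$ is a klt boundary. Run the MMP for
$$Q=K_X+\Theta+(k+1)L=N+\delta(G+B).$$
It is $L$-trivial, and we replace $X$ by its output. Now $Q$ is nef and $\alpha$-big, (\ref{twist}) still holds, and $A_0$ lies in the kernel of every element of $\fF(Q+L)$.

Let $R$ be a sufficiently divisible multiple of the effective divisor
$$E+\delta(G+B)+\tfrac1k(E+S)\equiv Q+L.$$
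By the base point free theorem, $Q$, $Q+L$ and $R$ are semiample over $A$. Put $\cV_m=\alpha_*\cO_X(mR)$ and $X'=\operatorname{Proj}_A\bigoplus_m\cV_m$. We may assume that this algebra is generated in degree $1$. The morphism $X\rw X'$ is birational, and $Q$ and $Q+L$ descend to $X'$. So $L$ descends, and $(X,B)$ is crepant to an lc pair $(X',B')$. Note that $\Supp B'\subset\Supp R$ on $X'$.
\smallskip

{\it Step 4. Cohomological supports.} For $m>0$ the divisor $mR-(K_X+\Theta)$ is nef and $\alpha$-big. By Kawamata-Viehweg vanishing, the pull-back of $\cV_m$ under any isogeny has no higher cohomology after any ample twist. So $\cV_m$ satisfies generic vanishing \cite[Theorem 1.2 and Corollary 3.2]{Ha}. In particular, all the loci $V^i(\cV_m)=\{P\in\Pic^0(A):H^i(\cV_m\otimes P)\neq0\}$ are contained in $V^0(\cV_m)$.

We claim that each irreducible component $W$ of $V^0(\cV_m)$ lies in a coset of $q^*\Pic^0(A')$. For large $j$, the $j$-fold sum of $W$ is a translate $P_1+T$ of the abelian subvariety $T$ generated by $W-W$. Put $R_1=jmR+\alpha^*P_1$. Then $|R_1\pm\alpha^*P|\neq\emptyset$ for all $P\in T$. Let $\Phi$ be a very general fiber of the Iitaka fibration of $R_1$, on a smooth model. For general $P\in T$, general members of these two systems restrict to divisors on $\Phi$ whose sum is the unique member of $|2R_1|_\Phi|$. So the homomorphism $T\rw\Pic^0(\Phi)$ takes finitely many values on a dense open set, and is therefore zero. Thus $X\rw A\rw\hat T$ factors rationally through the Iitaka fibration. It follows that the pull-back of an ample divisor on $\hat T$ belongs to $\fF(R)$. Hence $A_0$ is contracted in $\hat T$, that is, $T\subset q^*\Pic^0(A')$. This proves the claim.

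The Fourier-Mukai transform of $\cV_m$ is thus supported on finitely many disjoint cosets, and splits accordingly. By Mukai's equivalence \cite{Muk},
$$\cV_m=\bigoplus_\xi\cV_{m,\xi},\qquad\xi\in\Pic^0(A)/q^*\Pic^0(A')=\Pic^0(A_0),$$
where $\cV_{m,\xi}\otimes P$ has no cohomology unless $P\in\xi$. For $P\notin\xi$, the same equivalence on $A'$ gives $\mathbf Rq_*(\cV_{m,\xi}\otimes P)=0$. Let $A_y\cong A_0$ be a very general fiber of $q$. By generic flatness and base change, the transform of $\cV_{m,\xi}|_{A_y}$ is supported at the single point $\xi$. Hence $\cV_{m,\xi}|_{A_y}$ is a successive extension of copies of the line bundle $\xi^{-1}$ \cite{Muk}.

There are no non-zero maps between such bundles for different $\xi$. As the $\cV_m$ are torsion free, $\cV_{m,\xi}\cdot\cV_{m',\xi'}\subset\cV_{m+m',\xi+\xi'}$. The section defining $R$ lies in $\cV_{1,0}$. Let $\Lambda$ be the group generated by the finitely many $\xi$ with $\cV_{1,\xi}\neq0$.
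\smallskip

{\it Step 5. $\Lambda$ is infinite.} A non-zero homomorphism $\Lambda\rw\mathbb Z$ grades the algebra $\bigoplus\cV_m$, and so defines an action of $\Gm$ on $X'$. The action is non-trivial, since $\cV_1$ has two distinct weights. It preserves $R$, hence each component of $R$, hence $B'$. Lemma \ref{git} gives $\kappa(L)\geq0$.
\smallskip

{\it Step 6. $\Lambda$ is finite.} The homogeneous vector bundles on $A_y$ form an abelian category \cite{Muk}, closed under tensor products and duals. It is neutral Tannakian. Let $\mathcal C$ be the Tannakian subcategory generated by $\cV_1|_{A_y}$. It contains every $\cV_m|_{A_y}$, and its objects are successive extensions of line bundles in $\Lambda$. By \cite[Theorems 2.11 and 3.2]{DM}, there are a linear algebraic group $\mathsf G$ and a $\mathsf G$-torsor $\mathcal T\rw A_y$ such that taking associated bundles identifies the representations of $\mathsf G$ with $\mathcal C$. The torsor is connected, since $H^0(\mathcal T,\cO)=\cO(\mathsf G)^{\mathsf G}=\bC$.

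Let $X'_y\subset X'$ be the preimage of $A_y$. Its pull-back to $\mathcal T$ is a product $\mathcal T\times F$ with the diagonal action, where $F$ is a normal projective $\mathsf G$-variety. The section defining $R$ is a morphism in $\mathcal C$, so $R$ pulls back to a divisor of the form $\mathcal T\times R_F$. Since $\mathcal T$ is irreducible, $B'$ pulls back to $\mathcal T\times B_F$ for some $\mathsf G$-invariant divisor $B_F$. By adjunction, $L|_{X'_y}=-(K_{X'_y/A_y}+B'|_{X'_y})$. Taking $l$ sufficiently divisible, the direct image of $\cO_{X'_y}(lL)$ on $A_y$ is therefore the bundle associated with the representation $H^0(F,-l(K_F+B_F))$. So it belongs to $\mathcal C$. By (\ref{twist}), its twist by $P_0$ has a non-zero section. Hence $P_0|_{A_0}\in\Lambda$ is torsion, and Step 2 completes the proof.
\end{proof}
\bigskip

\begin{proof}[{\bf Proof of the Main Theorem}]
(1) The g-pair $(X,\Delta+L)$ is a CY structure, so $Y$ has one by Theorem \ref{cbf}. It suffices to show that
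\begin{equation}\label{cy}
\kappa(Y,-K_Y-B)\geq0\quad\text{for every CY structure }(Y,B+M).
\end{equation}
Take a $\bQ$-factorial dlt modification $(Y_1,B_1+M)$ \cite[\S3]{HLi}. Near the generic points of the lc centers $M$ descends to $Y_1$, so $(Y_1,B_1+(1+\varepsilon)M)$ is lc for small $\varepsilon>0$. Its adjoint divisor is $\sim_\bQ\varepsilon M_{Y_1}$, which is movable. Its MMP is thus small, and ends with a model $Y_2$ on which $M_{Y_2}\sim_\bQ-(K_{Y_2}+B_2)$ is nef. The pair $(Y_2,B_2)$ is lc, so $\kappa(M_{Y_2})\geq0$ by Theorem \ref{N}. Pushing forward to $Y$ gives (\ref{cy}).

(2) We may assume that $\dim Y>0$. The CY structure $(Y,B^Y+M^Y)$ is now klt. So we can take $Y_2$ to be a small $\bQ$-factorial modification of $Y$ on which $M^Y_{Y_2}$ is nef.

Fix $m$ with $mL$ Cartier and $H^0(X,mL)\neq0$. For general $y\in Y$ let $W_y\subset H^0(X,mL)$ be the space of sections vanishing on the fiber $F_y$, and let $r$ be its codimension. On a high model, $y\mapsto W_y$ is a morphism $\gamma$ to a Grassmannian. Let $V$ be the pull-back of the universal quotient bundle and put $J=\det V$. We claim that
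\begin{equation}\label{grass}
\dim\operatorname{Im}\gamma=\kappa(J)\leq\kappa(Y,-K_Y).
\end{equation}

Let $C$ be a curve as in Lemma \ref{curve}, with $J\cdot C>0$. Then $V|_C$ embeds in the direct image of $\cO_{X_C}(mL)$. It has a semistable subbundle $V_1$ of slope at least $J\cdot C/r$. Put $\lambda=J\cdot C/(2rm)$. For large divisible $k$ the bundle $S^kV_1(-km\lambda\cdot\mathrm{pt})$ is globally generated, so $L-\lambda F\sim_\bQ\Gamma\geq0$ on $X_C$. Since $(X,\Delta)$ is klt and $\Gamma|_F$ has a fixed class, Lemma \ref{curve} applies with $N=L$ and with $\delta$ independent of $C$ and of the model. By \cite{BDPP}, $cJ\preceq M^Y$ for some rational $c>0$.

Choose $0\leq J_0\sim J_{Y_2}$. Proposition \ref{W}, applied with the nef divisor $N=M^Y_{Y_2}$, gives $M^Y_{Y_2}\equiv cJ_0+E+M'_{Y_2}$. As before, we may assume that this is a $\bQ$-linear equivalence. For small $t>0$, the boundary $B^Y+t(cJ_0+E)$ and the nef part $(1-t)M^Y+tM'$ form a CY structure on $Y_2$. By (\ref{cy}), $\kappa(-K_{Y_2}-tcJ_0)\geq0$. This proves (\ref{grass}).

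Finally, by Theorem \ref{N} we can choose $m_0$ such that the map $\phi$ given by $|m_0L|$ has image of dimension $\kappa(L)$. Take $m=km_0$, where $k$ is so large that $\overline{\phi(F_y)}$ is cut out by forms of degree $k$ for general $y$. Then $W_y$ determines $\overline{\phi(F_y)}$, whose dimension is at most $\kappa(L|_F)$. Hence $\kappa(L)\leq\kappa(L|_F)+\dim\operatorname{Im}\gamma$, and (2) follows from (\ref{grass}).
\end{proof}

We close with two consequences. The first sharpens the dichotomy in \cite{CZ}. The second is an injectivity statement of the type studied in \cite{EG,Ch}.

\begin{cor}
In the setting of the Main Theorem, either
\begin{itemize}
\item[(1)] $Y$ is uniruled and some $|-mK_Y|$ contains a non-zero divisor; or
\item[(2)] $K_Y\sim_\bQ0$.
\end{itemize}
\end{cor}

\begin{proof}
Take $E\in|-mK_Y|$. If $E\neq0$, then $K_Y$ is negative on a general complete intersection curve, and $Y$ is uniruled by \cite{BDPP}.
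\end{proof}

\begin{cor}
In part (2) of the Main Theorem, assume that $\kappa(Y,-K_Y)=0$. Then for each $m>0$ with $mL$ Cartier, the restriction $H^0(X,mL)\rw H^0(F,mL|_F)$ to a general fiber is injective.
\end{cor}

\begin{proof}
By (\ref{grass}) the kernel $W_y$ does not depend on the general point $y$. Its elements thus vanish on a dense subset of $X$.
\end{proof}

\end{document}
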